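\documentclass[11pt]{amsart}
\usepackage[text={420pt,675pt},centering]{geometry}
\usepackage{amssymb,mathtools,mathrsfs}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Rd}{\mathbb{R}^d}
\newcommand{\Zd}{\mathbb{Z}^d}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\F}{\mathcal{F}}
\renewcommand{\a}{\mathbf{a}}
\newcommand{\ahom}{\bar{\mathbf{a}}}
\newcommand{\Ci}{\mathscr{C}_\infty}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Ab}{\overline{\mathcal{A}}}
\newcommand{\G}{\mathcal{G}}
\renewcommand{\S}{\mathcal{S}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\pc}{\mathfrak{p}_c}
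\newcommand{\ep}{\varepsilon}
\newcommand{\indc}{\mathbf{1}}
\newcommand{\uL}{\underline{L}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator*{\osc}{osc}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Optimal homogenization on percolation clusters]{Optimal homogenization rates and exponential tails on percolation clusters}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the optimal uniform rate and the optimal stochastic integrability in the homogenization of the random conductance model on a supercritical percolation cluster, in every dimension $d\geq2$. For a Dirichlet problem of size $R$ whose homogenized solution is regular, the error is at most $C(t+\log R)/R$ outside an event of probability $2e^{-t}$, and both terms are necessary. The large-scale regularity theory of Armstrong and Dario holds above a random scale with exponential tails, which is also optimal. Finally, the increments of the correctors have exponential tails. This proves a conjecture of Dario in dimension two, including its endpoint. In dimensions $d\geq3$ it gives the correct exponent, which is smaller than the conjectured one.
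\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Motivation and informal summary of results}

Let $d\geq2$ and $\lambda\in(0,1]$, and give the nearest-neighbor edges of $\Zd$ independent, identically distributed conductances $\a(e)\in\{0\}\cup[\lambda,1]$. An edge is \emph{open} if $\a(e)>0$. We assume that $\p:=\P[\a(e)>0]$ exceeds the percolation threshold $\pc(d)$, so that the open edges have a unique infinite cluster $\Ci$. We study the equation
\begin{equation}\label{e.eq}
\nabla\cdot\a\nabla u(x):=\sum_{y\sim x}\a(\{x,y\})\,(u(y)-u(x))=0,\qquad x\in\Ci .
\end{equation}
Its solutions are the harmonic functions of the random walk among the conductances~$\a$. When $\lambda=1$ this is the simple random walk on the cluster, and our results are new in that case too.

On large scales, solutions of~\eqref{e.eq} resemble harmonic functions on $\Rd$. The qualitative form of this fact is the quenched invariance principle~\cite{SS,BB,MP}. Barlow~\cite{Ba} proved Gaussian bounds and a Harnack inequality, and Benjamini, Duminil-Copin, Kozma and Yadin~\cite{BDKY} classified the solutions of linear growth. The quantitative theory begins with Armstrong and Dario~\cite{AD}. They bounded the homogenization error at scale $R$ by $R^{-\alpha}$ and proved regularity estimates of every order. These results hold for $R$ larger than a random scale $\X$ with $\P[\X>t]\leq2\exp(-ct^s)$. Both exponents $\alpha,s>0$ are small and unspecified.

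The rate was improved afterwards. Dario~\cite{Da} found the optimal spatial growth of the correctors, Gu~\cite{Gu} estimated their fluxes and the two-scale expansion, and Dario and Gu~\cite{DG} homogenized the Green's function at the rate $R^{-1+\delta}$. In all these works the exponent $s$ remains small. Armstrong and Dario expected that finding its best value would require a much finer understanding of the geometry of the cluster. Dario~\cite[Conjecture 1.1]{Da} proposed a value for the correctors, and the question is still described as unsettled in the recent paper of Gloria and Qi~\cite{GQ}. For uniformly elliptic coefficients, by contrast, the optimal exponents are known~\cite{AS,GNO,AKM,GO}.

In this paper we show that the optimal exponent is $s=1$ in every dimension, and that it is attained together with the optimal uniform rate $R^{-1}\log R$. The obstruction to doing better is a dead end: a tube of length $t$ attached to the cluster at one extremity. It has probability $e^{-O(t)}$, and every solution is constant along it. Our theorems say that, up to constants, no other defect is worse.

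The proof needs no percolation input beyond the classical estimate on well-connected boxes. Its main step, in Section~\ref{s.weak}, compares an arbitrary environment with a typical one. Talagrand's inequality provides a typical environment which differs from the given one on a set of edges that carries little of the gradient of a given solution. The correctors of the typical environment, which are controlled by~\cite{Da,Gu}, then serve as oscillating test functions in the manner of Tartar. The only error of leading order comes from jumps of the solution across badly connected regions, and it is linear in the probabilistic cost of these regions.

Sections~\ref{s.blocks} and~\ref{s.elliptic} contain the geometric estimates and a local boundedness estimate with exponential probability. Section~\ref{s.regularity} deduces the regularity theory by the excess decay method of Avellaneda and Lin~\cite{AL}, as developed in~\cite{AS,GNO,AKM,AD}. In Section~\ref{s.correctors} we bound the correctors by decomposing the field $(\a-\ahom)\nabla\phi$ into local pieces. The near locality of this field, the homogenization commutator, is an idea from~\cite{AKM,GO,DGO}. The sharp error estimates are proved in Section~\ref{s.dirichlet} and the lower bounds in Section~\ref{s.optimal}.

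\subsection{Notation and assumptions}

The constants $C$ and $c$ depend on $d$ and the law of $\a(e)$, and on the parameters fixed in the statement being proved. We write $X\leq\O_s(\theta)$ if $\E[\exp((X_+/\theta)^s)]\leq2$, and $\|X\|_{L^q}$ for the moments of a random variable. The $\sigma$-algebra generated by the edges with both endpoints in $U$ is $\F(U)$. A \emph{dyadic} number is an element of $\{1,2,4,\ldots\}$. We set $K:=20d$.

The open Euclidean ball is $B_r(x)$, and $B_r:=B_r(0)$. A sum over a subset of $\Rd$ runs over its lattice points. Diameters of subsets of $\Zd$ refer to the $\ell^\infty$ distance. We put
\[
\|u\|_{\uL^2(\Ci\cap B_r)}:=\Big(r^{-d}\sum_{\Ci\cap B_r}u^2\Big)^{1/2}.
\]
For $U\subseteq\Rd$, let $\A(U)$ be the space of functions $u:\Ci\to\R$ satisfying~\eqref{e.eq} at every vertex of $\Ci\cap U$. Let $\A_k$ consist of the $u\in\A(\Rd)$ with $\|u\|_{\uL^2(\Ci\cap B_r)}=o(r^{k+1})$, and let $\Ab_k$ be the space of harmonic polynomials of degree at most~$k$.

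We extend functions off the cluster through a map $\pi:\Rd\to\Ci$. It is the identity on $\Ci$. On a finite cluster it is constant, equal to the vertex of $\Ci$ which is $\ell^\infty$-nearest to the lexicographically first vertex of that cluster, with ties broken lexicographically. Finally, $\pi$ is constant on each cube $x+[-\frac12,\frac12)^d$, $x\in\Zd$. \emph{A function $u$ on $\Ci$ is always identified with $u\circ\pi$.} Thus $u\in\A(U)$ satisfies~\eqref{e.eq} at all lattice points of $U$. We write $\|u\|_r:=\sup_{B_r}|u|$.

A vector field is a map $h:\Zd\to\Rd$, and $h_j(x)$ is attached to the edge $\{x,x+e_j\}$. We set $\nabla_ju(x):=u(x+e_j)-u(x)$, and $\a h$ is the edgewise product. We also put
\[
\la g,h\ra:=\sum_{x\in\Zd}g(x)\cdot h(x),\qquad \|h\|_{(r)}:=\sum_{k=0}^2r^k\sup|\nabla^kh| .
\]
The symbols $D$ and $\Delta$ denote the derivative and the Laplacian on $\Rd$. We fix a radial $\eta\in C_c^\infty(B_1)$ with $\eta\geq0$ and $\int\eta=1$, and set $\eta_r:=r^{-d}\eta(\cdot/r)$. Lattice functions are regarded as constant on unit cubes, so that convolution with $\eta_r$ makes sense and commutes with~$\nabla$.

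By~\cite{AD}, there is for each $i$ a unique $\phi_i\in\A_1$ such that $\phi_i(0)=0$ and the \emph{corrector} $\chi_i(x):=\phi_i(x)-x_i$ is sublinear. The field $\nabla\phi_i$ is stationary. We write $\phi=(\phi_1,\ldots,\phi_d)$ and $\chi=(\chi_1,\ldots,\chi_d)$. By lattice symmetry the effective conductivity $\ahom$ is a positive scalar, so the homogenized equation is Laplace's equation.

\subsection{Statement of the main results}

The first result estimates the homogenization error in the uniform norm, both for arbitrary solutions and for the Dirichlet problem. Below, $C^\gamma$ means $C^{0,\gamma}$ if $\gamma\leq1$ and $C^{1,\gamma-1}$ if $\gamma>1$.

\begin{theorem}[Quantitative homogenization]\label{t.homog}
There exist $C<\infty$ and a random variable $\X\geq2$ with
\[
\X\leq\O_1(C)
\]
such that the following hold for every $R\geq\X$, with $\ep:=(\X+\log R)/R$.
\begin{enumerate}
\item[(i)] For every $u\in\A(B_R)$ there is a harmonic function $\bar u$ on $B_{R/2}$ such that
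\[
\|u-\bar u\|_{L^\infty(\Ci\cap B_{R/2})}\leq C\ep\,\|u\|_{\uL^2(\Ci\cap B_R)} .
\]
\item[(ii)] Let $U\subseteq B_1$ be a Lipschitz domain and $\gamma\in(0,2)$. Let $\bar u\in C^\gamma(\Rd)$ be harmonic in $U$, and let $u\in\A(RU)$ agree with $\bar u(\cdot/R)$ on $\Ci\setminus RU$. Then, for a deterministic constant $C'$ which also depends on $U$ and $\gamma$,
\[
\big\|u-\bar u(\cdot/R)\big\|_{L^\infty(\Ci\cap RU)}\leq C'\|\bar u\|_{C^\gamma}\cdot
\begin{cases}\ep^\gamma&\text{if }\gamma<1,\\ \ep\log(2+\ep^{-1})&\text{if }\gamma=1,\\ \ep&\text{if }\gamma>1.\end{cases}
\]
\end{enumerate}
\end{theorem}

The same random scale governs the regularity theory.

\begin{theorem}[Regularity theory]\label{t.reg}
Let $\X$ be as in Theorem~\ref{t.homog}. For every integer $k\geq0$ and $\delta\in(0,1)$ there is $C<\infty$ such that the following hold.
\begin{enumerate}
\item[(i)] There is a linear bijection $\Phi:\Ab_k\to\A_k$ such that, for all $p\in\Ab_k$ and $r\geq\X$,
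\[
\|\Phi p-p\|_{L^\infty(\Ci\cap B_r)}\leq C(\X/r)^\delta\,\|p\|_{L^\infty(B_r)} .
\]
\item[(ii)] For every $R\geq2\X$ and $u\in\A(B_R)$ there is $\psi\in\A_k$ such that, for all $r\in[\X,R/2]$,
\[
\|u-\psi\|_{L^\infty(\Ci\cap B_r)}\leq C(r/R)^{k+1}\|u\|_{\uL^2(\Ci\cap B_R)} .
\]
\end{enumerate}
\end{theorem}

This strengthens~\cite[Theorem 2]{AD} in three ways: the exponent $s$ is raised to $1$, the exponent $\delta$ is arbitrary in $(0,1)$, and the norms on the left are uniform. The form $r^{-\delta'}$ in which the error in~(i) is written in~\cite{AD} follows for $r\geq\X^{1/s}$, for any $s<1$.

\begin{theorem}[Correctors]\label{t.corr}
There exists $C<\infty$ such that, for all $x,y\in\Zd$ and $t\geq1$,
\[
\P\Big[|\chi(x)-\chi(y)|>C\Big(t+\indc_{\{d=2\}}\sqrt{t\log(2+|x-y|)}\Big)\Big]\leq e^{-t}.
\]
In particular, $|\chi(x)-\chi(y)|\leq\O_1(C\log^{1/2}(2+|x-y|))$ if $d=2$, and $|\chi(x)-\chi(y)|\leq\O_1(C)$ if $d\geq3$.
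\end{theorem}

Dario~\cite{Da} proved the last two bounds with a small exponent $s$ in place of $1$. He conjectured them for every $s<2(d-1)/d$. In dimension two, Theorem~\ref{t.corr} proves this conjecture and reaches the endpoint. In dimensions $d\geq3$ the conjecture is false, by part~(i) of the next result.

\begin{theorem}[Optimality]\label{t.opt}
Assume $\p<1$. There exist $C<\infty$ and $c>0$ such that the following hold.
\begin{enumerate}
\item[(i)] For every integer $n\geq1$, $\ \P[0,ne_1\in\Ci,\ \chi_1(0)-\chi_1(ne_1)=n]\geq e^{-Cn}$.
\item[(ii)] Let $\mathcal E_R$ be the left side in Theorem~\ref{t.homog}(ii), with $U=B_1$ and $\bar u(x)=x_1$ on $B_2$. Then $\P[\mathcal E_R\geq n/(2R)]\geq e^{-Cn}$ for all integers $1\leq n<R$. Moreover, $\P[\mathcal E_R\geq cR^{-1}\log R]\to1$ as $R\to\infty$.
\item[(iii)] Suppose that Theorem~\ref{t.reg}(ii) holds for $k=0$ with some random variable $\X'$ in place of $\X$ and some deterministic constant, even with $\uL^2$ in place of $L^\infty$. Then there is $C'<\infty$ such that $\P[\X'>r]\geq e^{-C'r}$ for all $r\geq4$.
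\end{enumerate}
\end{theorem}

So none of Theorems~\ref{t.homog}--\ref{t.corr} holds with an exponent $s>1$, and the logarithm in $\ep$ cannot be reduced.

We close with what is not done here. The optimality of the rate concerns the uniform norm; in averaged norms the logarithm may be improvable. The estimate of~\cite[Theorem 1]{AD} bounds an $L^2$ error, up to the boundary of a cube, by an $L^p$ norm of $\nabla u$. We do not determine the best exponents for that pair of norms. Nor do we track the dependence of the constants on $\p-\pc$; see~\cite{AK,AKL,GHL} for work in that direction.

\section{Good blocks and known estimates}\label{s.blocks}

This section collects the geometric facts about the cluster that we need, followed by the results quoted from the literature.

\subsection{Good blocks}

An \emph{$\ell$-block} is a set $Q=\ell z+\{0,\ldots,\ell-1\}^d$ with $z\in\Zd$. We denote by $Q^k$ the union of the $\ell$-blocks whose labels are within $\ell^\infty$ distance $k$ of $z$. Call a cluster \emph{large} if its diameter is at least $\ell$. The block $Q$ is \emph{good} if every block of $Q^4$ meets a large cluster, and any two vertices of $Q^4$ lying in large clusters are joined by an open path in $Q^8$. Otherwise it is \emph{bad}. This depends only on the edges in $Q^8$. By~\cite[Theorem 5]{PP} and~\cite[(2.24)]{AP}, a block is bad with probability at most $Ce^{-c\ell}$. Since the dependence has finite range, for $\ell\geq C$ we have
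\begin{equation}\label{e.bad}
\P[\,n\text{ given distinct $\ell$-blocks are all bad}\,]\leq e^{-c\ell n}.
\end{equation}

A block is \emph{regular} if it is good and meets $\Ci$. If $Q$ is regular, then $\Ci$ is the only large cluster meeting $Q^4$, and it meets every block of $Q^4$. Hence every good block in $Q^4$ is regular, and $\pi(Q^1)\subseteq Q^3$. Summing along open paths, we get, for every $u:\Ci\to\R$,
\begin{equation}\label{e.oscblock}
\Big(\osc_{Q^1}u\Big)^2\leq C\ell^{d}\sum_{Q^8}\nabla u\cdot\a\nabla u\qquad\text{if $Q$ is regular.}
\end{equation}

\begin{lemma}\label{l.pi}
Let $r,t\geq1$. With probability at least $1-Cr^de^{-ct}$, every finite cluster meeting $B_r$ has diameter at most $t$, and $|\pi(x)-x|\leq t$ for all $x\in B_r$.
\end{lemma}

\begin{proof}
A large cluster that meets a good $\ell$-block $Q$ meets every block of $Q^4$, so it is also large at scale $2\ell$. Therefore $Q$ is regular if, for every $j\geq0$, the $2^j\ell$-block containing it is good. This has probability at least $1-Ce^{-c\ell}$. Take $\ell=\lfloor t/(10d)\rfloor$ and a union bound.
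\end{proof}

\subsection{An isoperimetric inequality}

The next lemma is a variant of the inequalities in~\cite{MR,BBHK,Pe}, with a similar proof. What matters for us is that the threshold is on the diameter of the set.

\begin{lemma}\label{l.iso}
Let $r,t\geq1$. With probability at least $1-Cr^de^{-ct}$, the following holds. If $A\subseteq\Ci\cap B_r$ is connected through open edges and has diameter at least $t$, then at least $c|A|^{1-1/d}$ open edges have exactly one endpoint in $A$.
\end{lemma}

\begin{proof}
We use $L$-blocks, where $L$ is a large constant. Let $\mathcal U$ be the set of blocks meeting $A$; it is connected. Let $\Gamma$ be the set of blocks adjacent to $\mathcal U$ that lie in the unbounded component of its complement. Then $\Gamma$ is connected for the $\ell^\infty$ adjacency~\cite{DP,Ti}. Since it surrounds $\mathcal U$, we have $|\Gamma|\geq t/L$ and $|\Gamma|\geq c|A|^{1-1/d}$.

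There are at most $C(d)^n$ such connected sets of $n$ blocks containing a given block. By~\eqref{e.bad}, if $L$ is large, then with probability at least $1-Cr^de^{-ct}$ at least half of the blocks of every possible $\Gamma$ are good. A good block $Q\in\Gamma$ contains a vertex of a large cluster, which is not in $A$. A neighboring block contains a vertex of $A$. These two vertices are joined in $Q^8$, so $Q^8$ contains an open edge with exactly one endpoint in $A$. Each edge is counted at most $17^d$ times.
\end{proof}

\subsection{Quoted results}

We use three facts about~\eqref{e.eq}. Set
\[
g_i:=\a\nabla\phi_i-\ahom e_i .
\]
This field is stationary and divergence-free. For some $s>0$ the following hold.
\begin{enumerate}
\item[(A)] \cite[Theorem 2]{AD} Almost surely, for every $k$, $\dim\A_k=\dim\Ab_k$, and each $u\in\A_k$ satisfies $\|u\|_{\uL^2(\Ci\cap B_r)}=O(r^k)$.
\item[(B)] \cite[Theorem 1]{Da} $|\chi(x)-\chi(y)|\indc_{\{x,y\in\Ci\}}\leq\O_s(C\log^{1/2}(2+|x-y|))$.
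\item[(C)] \cite[Proposition 1.1]{Gu} The average of $g_i$ over a cube of side $m$ has modulus at most $\O_s(Cm^{-d/2})$. In particular $\E[g_i]=0$.
\end{enumerate}
We also use two concentration inequalities.
\begin{enumerate}
\item[(D)] \cite[Theorem 4.1.1]{Ta} Let $\mathsf A$ be a set of configurations of finitely many edges with $\P[\mathsf A]\geq\frac12$. With probability at least $1-2e^{-t/4}$, for every family of weights $w_e\geq0$ there is $\a'\in\mathsf A$ such that $\sum_{e:\,\a(e)\neq\a'(e)}w_e\leq\sqrt t\,\|w\|_{\ell^2}$.
\item[(E)] Let $\beta>0$, and let $Y_n$ be independent centered random variables with $\|Y_n\|_{L^q}\leq b_nq^{1+\beta}$ for all $q\geq2$. Then, for all $q\geq2$,
\[
\Big\|\sum_nY_n\Big\|_{L^q}\leq C(\beta)\big(\sqrt q\,\|b\|_{\ell^2}+q^{1+\beta}\|b\|_{\ell^\infty}\big).
\]
This is the moment bound of~\cite{HMO} for Weibull variables, combined with symmetrization and contraction; see~\cite[Theorem 3.1]{KC}.
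\end{enumerate}

\section{Elliptic inequalities on the cluster}\label{s.elliptic}

We use the Caccioppoli inequality in the following form, which requires only $0\leq\a\leq1$. If $r\geq4$ and $u$ satisfies~\eqref{e.eq} at the lattice points of $B_{2r}(x)$, then
\begin{equation}\label{e.cacc}
\sum_{B_r(x)}\nabla u\cdot\a\nabla u\leq Cr^{d-2}\Big(\osc_{B_{2r}(x)}u\Big)^2 .
\end{equation}

The main result of this section is a local boundedness estimate. By the maximum principle, the level sets of a solution reach the boundary, so isoperimetry is needed only for sets of macroscopic diameter. We use Stampacchia's method~\cite{St}, which requires only a bounded number of cutoff functions.

\begin{proposition}[Local boundedness]\label{p.bounded}
There exists $c_0(d)>0$ with the following property. Let $r\geq1/c_0$, and suppose that the inequality of Lemma~\ref{l.iso} holds for the connected subsets of $\Ci\cap B_r$ of diameter at least $c_0r$. Then, for every $u\in\A(B_r)$,
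\[
\|u\|_{L^\infty(\Ci\cap B_{3r/4})}\leq C\|u\|_{\uL^2(\Ci\cap B_r)} .
\]
\end{proposition}

\begin{proof}
Let $p_j:=2(1+1/d)^j$ and let $n$ be the first index with $p_n>d$. Put $\rho:=r/(8n+8)$ and $r_j:=r-2j\rho$, so that $r_{n+1}=3r/4$. The function $f:=|u|$ is a subsolution. Fix $j\leq n$, write $p=p_j$, and normalize $f$ so that $r^{-d}\sum_{\Ci\cap B_{r_j}}f^p\leq1$.

Choose $0\leq\xi\leq1$ equal to $1$ on $B_{r_j-\rho}$, vanishing outside $B_{r_j-\rho/2}$, with $|\nabla\xi|\leq C/r$. For $s>0$, let $A_s$ be the union of the open-edge components of $\{x\in\Ci:\xi f(x)>s\}$ that meet $B_{r_{j+1}}$. By the maximum principle each of them contains, or is adjacent to, a vertex outside $B_{r_j-\rho}$. If $c_0$ is small, its diameter is therefore at least $c_0r$. Summing over the components, we see that at least $c|A_s|^{1-1/d}$ open edges leave $A_s$.

\emph{Step 1.} Let $F:=(\xi f-s)\indc_{A_s}$, and let $A_s^+$ consist of $A_s$ and its neighbors along open edges. We show that
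\begin{equation}\label{e.levelenergy}
\la\nabla F,\a\nabla F\ra\leq Cr^{-2}\sum_{A_s^+}f^2 .
\end{equation}
Consider an open edge $\{x,y\}$ meeting $A_s$. Write $\delta F:=F_x-F_y$, similarly for the other functions, and $\bar f:=\max(f_x,f_y)$. Then
\[
(\delta F)^2\leq\delta(\xi f)\,\delta F=\delta f\,\delta(\xi F)+\delta\xi\,(f_yF_x-f_xF_y).
\]
If $F_x$ or $F_y$ vanishes, the last bracket is at most $\bar f|\delta F|$ in absolute value. Otherwise it equals $f_y\delta F-F_y\delta f$, with $0\leq F_y\leq\xi_yf_y$ and $\xi_y\delta f=\delta F-f_x\delta\xi$. In both cases it is bounded by $2\bar f|\delta F|+\bar f^2|\delta\xi|$. Multiply by $\a$ and sum over the edges. Since $\la\a\nabla f,\nabla(\xi F)\ra\leq0$, Young's inequality gives~\eqref{e.levelenergy}.

\emph{Step 2.} Let $s<\tau<s'$. The function $F$ crosses the level $\tau-s$ on each open edge leaving $A_\tau$. Integrating over $\tau$ and using~\eqref{e.levelenergy} and H\"older's inequality, we find that $m(s):=r^{-d}|A_s|$ satisfies
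\begin{equation}\label{e.stamp}
(s'-s)\,m(s')^{1-1/d}\leq Cr^{1-d}\sum|\a\nabla F|\leq C\,m(s)^{1-1/p}.
\end{equation}
Since $m(s)\leq s^{-p}$, this gives $m(2s)\leq Cs^{-pd/(d-1)}$. Now $A_s$ contains $\{f>s\}\cap\Ci\cap B_{r_{j+1}}$, and $p_{j+1}<pd/(d-1)$. Hence $r^{-d}\sum_{\Ci\cap B_{r_{j+1}}}f^{p_{j+1}}\leq C$, and we may pass from $j$ to $j+1$. When $j=n$, the power of $m$ on the right of~\eqref{e.stamp} exceeds the one on the left. Stampacchia's lemma~\cite[Lemme 4.1]{St} then gives $m(C)=0$.
\end{proof}

\section{Harmonic approximation with exponential probability}\label{s.weak}

We measure homogenization through the \emph{commutator}
\[
\Xi(u):=(\a-\ahom)\nabla u .
\]
We first show that it is weakly small for every bounded solution, with the optimal probability. We then deduce that solutions are uniformly close to harmonic functions.

\subsection{Two identities}

For functions $f,k$ on $\Zd$, let $f^+\nabla k$ be the field with components $f(x+e_j)\nabla_jk(x)$. Thus $\nabla(fk)=k\nabla f+f^+\nabla k$.

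Let $h$ be a finitely supported vector field and let $\a'$ be a second environment. Suppose that, on the support of $h$, the function $u$ solves the equation for $\a$ and $\phi'_1,\ldots,\phi_d'$ solve it for $\a'$. Set $\chi_i':=\phi_i'-x_i$ and $g_i':=\a'\nabla\phi_i'-\ahom e_i$. For any function $v$ we have $\la\a\nabla u,\nabla(\chi_i'h_i)\ra=0$ and $\la g_i',\nabla(vh_i)\ra=0$. Expanding and subtracting these relations gives
\begin{multline}\label{e.identity}
\la\a\nabla u-\ahom\nabla v,h\ra\\
=\sum_{i=1}^d\Big(\la\a\nabla u-\a'\nabla v,\,h_i\nabla\phi_i'\ra+\la\a\nabla u,\,(\chi_i')^+\nabla h_i\ra-\la g_i',\,v^+\nabla h_i\ra\Big).
\end{multline}

Next let $\sigma\geq2d$ and $\zeta\in C_c^\infty(B_\sigma(x))$. Define the field $H_\zeta$ by letting $(H_\zeta)_j(y)$ be the integral of $\partial_j\zeta$ over the unit face centered at $y+\frac12e_j$ and orthogonal to $e_j$. It is supported in $B_{\sigma+d}(x)$. By Taylor's formula,
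\[
\|H_\zeta\|_{(\sigma)}\leq C\sigma^2\sup|D^3\zeta|,\qquad|H_\zeta-\nabla\zeta|\leq C\sup|D^3\zeta| .
\]
The divergence theorem on unit cubes gives $\int u\,\Delta\zeta=-\la\nabla u,H_\zeta\ra$. If $u\in\A(B_{4\sigma}(x))$, then $\la\a\nabla u,\nabla\zeta\ra=0$, and so by~\eqref{e.cacc}
\begin{equation}\label{e.laplace}
\Big|\ahom\int u\,\Delta\zeta-\la\Xi(u),H_\zeta\ra\Big|\leq C\sigma^{d-1}\sup|D^3\zeta|\osc_{B_{4\sigma}(x)}u .
\end{equation}
Besides $\zeta=\eta_r$, we will use the radial function $\zeta_r\in C_c^\infty(B_{2r})$ which solves
\begin{equation}\label{e.zeta}
\Delta\zeta_r=\eta_r-\eta_{2r},\qquad\text{and satisfies}\quad|D^k\zeta_r|\leq C_kr^{2-d-k}.
\end{equation}

\subsection{The weak estimate}

\begin{proposition}\label{p.weak}
Fix $\kappa\in(0,\frac14]$. Let $r\geq1$ and $t\geq r^\kappa$. With probability at least $1-Ce^{-ct}$, every $u\in\A(B_{Kr})$ with $\osc_{B_{Kr}}u\leq1$ has the following properties.
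\begin{enumerate}
\item[(i)] For every vector field $h$ supported in $B_r$,
\[
|\la\Xi(u),h\ra|\leq Ct\,r^{d-2}\|h\|_{(r)} .
\]
\item[(ii)] There is a function $V:\Zd\to\R$ such that
\[
\sum_{B_{r/2}}|u-V|\leq Cr^d\Big(\frac tr+r^{-1/16}\Big),\qquad\sum_{B_{r/2}}|\nabla V|\leq Cr^{d-1}.
\]
\end{enumerate}
\end{proposition}

\begin{proof}
If $t\geq cr$, then (i) follows from~\eqref{e.cacc} and a summation by parts, and (ii) holds with a constant $V$. We may thus assume that $r$ is large, $t\leq r/4$, and $0\leq u\leq1$ in $B_{Kr}$. Set $\ell:=\lceil r^{\kappa/(4d)}\rceil$, so that $\ell^{4d}\leq Ct$.

\emph{Step 1. Typical environments.} Let $\mathsf A$ be the compact set of configurations $\a'$ of the edges meeting $B_{Kr}$ for which there exist solutions $\phi_1',\ldots,\phi_d'$ in $B_{Kr}$ satisfying
\begin{equation}\label{e.typical}
|\chi_i'|\leq\ell\ \text{ in }B_{Kr+1},\qquad|\la g_i',w\ra|\leq\ell\,r^{d/2}\|\nabla w\|_{\ell^2}\ \text{ for all $w$ supported in }B_{2r}.
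\end{equation}
We claim that $\P[\mathsf A]\geq\frac12$. By (B), Lemma~\ref{l.pi} and a union bound, $|\chi|\leq(\log r)^C$ in $B_{Kr+1}$ with probability tending to one. For the flux, take a cube $\square\supseteq B_{2r}$ whose side is dyadic and at most $Cr$. Let $(\cdot)_m$ denote averaging over its dyadic subcubes of side $m$. Write $w$ as its mean plus the differences $(w)_m-(w)_{2m}$. The Poincar\'e inequality gives
\[
|\la g_i,w\ra|\leq C\|\nabla w\|_{\ell^2}\sum_{m}m\,\|(g_i)_m\|_{\ell^2(\square)} .
\]
By (C) the sum has expectation at most $Cr^{d/2}\log r$. This proves the claim.

From now on we assume that the conclusion of (D) holds for $\mathsf A$, that $\Ci$ meets $B_r$, and that at most $t/\ell$ of the $\ell$-blocks in $B_{Kr/2}$ are bad. By~\eqref{e.bad}, with $n=\lceil t/\ell\rceil$, the last condition fails with probability at most $(Cr^d)^ne^{-c\ell n}\leq e^{-ct}$. So all three conditions hold with probability at least $1-Ce^{-ct}$.

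\emph{Step 2. Cutting out the bad region.} Let $\G$ be the union of the regular blocks. Let $\S$ be the union of $Q^2$ over the bad blocks $Q\subseteq B_{Kr/2}$, so that $|\S|\leq Ct\ell^{d-1}$. With the $\ell^\infty$ distance, define
\[
\theta:=\min\big\{1,\ \ell^{-1}\dist(\cdot,\Zd\setminus\G)\big\},\qquad v:=\theta u .
\]
If $x\in B_{2r}\setminus\S$ lies in the block $Q$, then the blocks of $Q^2$ are good, and either all or none of them are regular. In the first case $\theta=1$ at $x$ and its neighbors. In the second case $\theta=0$ at these points and $x\notin\Ci$. Therefore
\begin{equation}\label{e.offS}
\nabla\theta=0\quad\text{and}\quad\a\nabla u-\a'\nabla v=\indc_{\G}\,(\a-\a')\nabla u\qquad\text{in }B_{2r}\setminus\S,
\end{equation}
for any environment $\a'$. By~\eqref{e.oscblock} and~\eqref{e.cacc},
\begin{equation}\label{e.gradG}
\|\nabla u\|_{\ell^2(\G\cap B_{2r})}+\|\a\nabla u\|_{\ell^2(B_{2r})}\leq C\ell^dr^{d/2-1}.
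\end{equation}
Since $\nabla v=\theta\nabla u+u^+\nabla\theta$ and $|\nabla\theta|\leq C\ell^{-1}\indc_\S$ in $B_{2r}$, it follows that
\begin{equation}\label{e.gradv}
\|\nabla v\|_{\ell^2(B_{2r})}\leq C\ell^d\sqrt t\,r^{d/2-1},\qquad\|\nabla v\|_{\ell^1(B_{2r})}\leq C\ell^dr^{d-1}.
\end{equation}

We also need to know that $v$ is close to $u$. There are at most $r/(4\ell)$ bad blocks, so some cubical shell of blocks between $[-3r,3r]^d$ and $[-4r,4r]^d$ contains none. The shell meets $\Ci$, so all its blocks are regular. The same then holds for each row of blocks, parallel to $e_1$ and inside the shell, that contains no bad block. Hence at most $Ctr/\ell^2$ blocks inside the shell fail to be regular, and
\begin{equation}\label{e.uv}
\sum_{B_{2r}}|u-v|\leq Ct\,r\,\ell^{d-2}.
\end{equation}

\emph{Step 3. Comparison with a typical environment.} We claim that, for all $h$ supported in $B_r$,
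\begin{equation}\label{e.main}
|\la\a\nabla u-\ahom\nabla v,h\ra|\leq Cr^{d-2}\big(t\sup|h|+\ell^{2d}\sqrt t\,\|h\|_{(r)}\big).
\end{equation}
Apply (D) with the weight $|\nabla_ju(x)|\indc_{\{x\in\G\cap B_{2r}\}}$ on the edge $\{x,x+e_j\}$. This gives $\a'\in\mathsf A$, and we use~\eqref{e.identity} with the functions $\phi_i'$ from~\eqref{e.typical}. Note that $|\nabla\phi_i'|\leq C\ell$.

Consider the first term on the right of~\eqref{e.identity}. By~\eqref{e.offS}, \eqref{e.gradG} and the choice of $\a'$, the sum outside $\S$ is at most $C\ell^{d+1}\sqrt t\,r^{d/2-1}\sup|h|$. On $\S$ we write
\[
\a\nabla u-\a'\nabla v=(\a\nabla u-\a'\theta\nabla u)-\a'u^+\nabla\theta .
\]
By~\eqref{e.gradG}, the bracket contributes at most
\[
C\ell\,|\S|^{1/2}\ell^dr^{d/2-1}\sup|h|\leq C\ell^{2d}\sqrt t\,r^{d/2-1}\sup|h| .
\]
The oscillation of $\phi_i'$ on a ball of radius $C\ell$ is at most $C\ell$. Thus~\eqref{e.cacc} gives $\sum_Q|\a'\nabla\phi_i'|\leq C\ell^d$ for each block $Q$ meeting $B_{2r}$. So the remaining part contributes at most
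\[
C\ell^{-1}|\S|\sup|h|\leq Ct\,\ell^{d-2}\sup|h| .
\]
This is the term of leading order, and in dimension two it involves no power of $\ell$.

By~\eqref{e.cacc}, the second term in~\eqref{e.identity} is at most $C\ell r^{d-2}\|h\|_{(r)}$. By~\eqref{e.typical} and~\eqref{e.gradv}, the third is at most $C\ell^{d+1}\sqrt t\,r^{d-2}\|h\|_{(r)}$. Since $d/2-1\leq d-2$ and $\ell\leq r$, this proves~\eqref{e.main}.

\emph{Step 4. Conclusion.} A summation by parts and~\eqref{e.uv} give $|\la\nabla(u-v),h\ra|\leq Ct\ell^{d-2}\|h\|_{(r)}$. Together with~\eqref{e.main} and $\ell^{2d}\leq C\sqrt t$, this proves~(i).

For (ii), let $\rho:=r^{7/8}$ and $V:=v*\eta_\rho$. As $\ell^d\leq Cr^{1/16}$, the first bound follows from~\eqref{e.gradv} and~\eqref{e.uv}. For the second, let $H$ be a field supported in $B_{r/2}$ with $|H|\leq1$, and put $h:=H*\eta_\rho$. Then $|h|\leq1$ and $\|h\|_{(r)}\leq Cr^{1/4}$. By~\eqref{e.main} and~\eqref{e.cacc},
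\[
\ahom\,|\la\nabla V,H\ra|\leq|\la\a\nabla u,h\ra|+Cr^{d-2}\big(t+r^{1/8+1/2+1/4}\big)\leq Cr^{d-1}.\qedhere
\]
\end{proof}

\subsection{The uniform estimate}

\begin{proposition}\label{p.approx}
There exist $\alpha(d)\in(0,\frac12)$ and a random variable $\Y\geq1$ with $\Y\leq\O_1(C)$ such that the following hold for every $r\geq\Y$ and $u\in\A(B_r)$.
\begin{enumerate}
\item[(a)] $|\pi(x)-x|\leq r/100$ for all $x\in B_r$.
\item[(b)] $\|u\|_{2r/3}\leq C\|u\|_{\uL^2(\Ci\cap B_r)}$.
\item[(c)] There is a harmonic function $\bar u$ on $B_{r/(16K)}$ with $\|u-\bar u\|_{r/(16K)}\leq C(\Y/r)^\alpha\|u\|_r$.
\end{enumerate}
\end{proposition}

\begin{proof}
For $\sqrt r\leq t\leq r$, let $E(r,t)$ be the event on which the conclusion of Proposition~\ref{p.weak} holds with $\kappa=\frac14$, and those of Lemmas~\ref{l.pi} and~\ref{l.iso} hold in $B_{2Kr}$. Then $\P[E(r,t)]\geq1-Ce^{-ct}$. Let $\Y_0$ be the least dyadic $y$ such that $E(r,\sqrt{yr})$ holds for all dyadic $r\geq y$. A union bound gives $\Y_0\leq\O_1(C)$. We take for $\Y$ a large multiple of $\Y_0$.

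Given $R\geq\Y$, choose a dyadic $r$ with $Kr\leq R<2Kr$ and put $t:=\sqrt{\Y_0r}$. The ratio $t/r$ is as small as we wish. So (a) holds at scale $R$, and (b) follows from (a) and Proposition~\ref{p.bounded}.

To prove (c), assume $\|u\|_{Kr}\leq1$. Set
\[
\delta:=(t/r)^{1/8},\qquad\sigma:=\delta^{1/(d+4)}r,\qquad\rho:=(\sigma/r)^{1/(d+2)}r .
\]
Note that $r^{-1/16}\leq\delta$. Apply~\eqref{e.laplace} in the ball $B_{r/2}$ with $\zeta=\eta_\sigma(y-\cdot)$, $y\in B_{r/4}$. By Proposition~\ref{p.weak}(i),
\[
r^2|\Delta(u*\eta_\sigma)|\leq C\delta(r/\sigma)^{d+3}=C\sigma/r\quad\text{in }B_{r/4}.
\]
Let $\bar u$ be the harmonic function in $B_{r/4}$ with the boundary values of $u*\eta_\sigma$. Then $|\bar u|\leq1$ and $|\bar u-u*\eta_\sigma|\leq C\sigma/r$. By Proposition~\ref{p.weak}(ii), $r^{-d}\int_{B_{r/4}}|u-\bar u|\leq C\sigma/r$.

Let $x\in\Ci\cap B_{r/7}$. Since $|D\bar u|\leq C/r$ in $B_{r/5}$, and $t\leq c_0\rho$, Proposition~\ref{p.bounded} applied to $u-\bar u(x)$ in $B_\rho(x)$ yields
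\[
|u(x)-\bar u(x)|\leq C\frac\rho r+C\Big(\frac{r^d}{\rho^d}\cdot\frac\sigma r\Big)^{1/2}\leq C\frac\rho r .
\]
As $|\pi(x)-x|\leq t$, this bound extends to all $x\in B_{r/8}$. Finally, $\rho/r$ is a positive power of $\Y_0/r$ that depends only on $d$.
\end{proof}

\section{Regularity theory}\label{s.regularity}

Given (A), the passage from harmonic approximation to regularity is deterministic. We state it for a general exponent because it will be used twice.

\begin{proposition}\label{p.reg}
Let $\alpha\in(0,1)$ and $\Y\geq1$ be such that (a)--(c) of Proposition~\ref{p.approx} hold for all $r\geq\Y$. For every $k\geq0$ there exist $C<\infty$ and a linear bijection $\Phi:\Ab_k\to\A_k$ such that
\begin{equation}\label{e.Phi}
\|\Phi p-p\|_r\leq C(\Y/r)^\alpha\|p\|_r\qquad\text{for all }r\geq\Y .
\end{equation}
Moreover, for every $R\geq\Y$ and $u\in\A(B_R)$ there is $\psi\in\A_k$ such that
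\begin{equation}\label{e.Ck1}
\|u-\psi\|_r\leq C(r/R)^{k+1}\|u\|_R\qquad\text{for all }r\in[\Y,R].
\end{equation}
\end{proposition}

\begin{proof}
Write $\omega(r):=(\Y/r)^\alpha$. Let $\theta\leq1/(32K)$, $r\geq\Y$, $u\in\A(B_r)$ and $q\in\Ab_k$. By (c) and Taylor's formula for $\bar u-q$,
\begin{equation}\label{e.onestep}
\inf_{q'\in\Ab_k}\|u-q'\|_{\theta r}\leq C\theta^{k+1}\|u-q\|_r+C\omega(r)\|u\|_r .
\end{equation}
It suffices to prove~\eqref{e.Phi} and~\eqref{e.Ck1} for $r$ larger than a constant multiple of $\Y$.

\emph{Step 1. The map $\Phi$.} We argue by induction on $k$. For $k=0$ both spaces consist of the constants. Let $k\geq1$, $r_0\geq\Y$ and $u\in\A_k$. By (A) and (b), the norm $M(u):=\sup_{r\geq r_0}r^{-k}\|u\|_r$ is finite. In this step the constants do not depend on $r_0$.

Let $e(r):=r^{-k}\inf_{q\in\Ab_k}\|u-q\|_r$. For a suitable $\theta$, \eqref{e.onestep} gives $e(\theta r)\leq\frac12e(r)+C\omega(r)M(u)$. Since $e$ is bounded, we may iterate from infinity and obtain $e(r)\leq C\omega(r)M(u)$ for $r\geq r_0$. Let $q_r$ be minimizers at the radii $r=2^jr_0$. Then
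\[
\|q_{2r}-q_r\|_r\leq C\omega(r)M(u)r^k,
\]
and the same bound holds for each homogeneous part. Summing over larger radii, we see that the parts of degree $k$ converge to a limit $p$, and that the one of $q_r$ is within $C\omega(r)M(u)r^k$ of $p$ on $B_r$. Summing over smaller radii and using $\alpha<1$, we see that the part of $q_r$ of degree less than $k$ is within the same distance of the corresponding part $q$ of $q_{r_0}$. Also $\|q\|_r\leq CM(u)r^k$. By the induction hypothesis, $u':=u-\Phi q$ therefore satisfies
\begin{equation}\label{e.uprime}
\|u'-p\|_r\leq C\omega(r)M(u)r^k\qquad\text{for all }r\geq r_0 .
\end{equation}

The polynomial $p$ is characterized by $\|u-p\|_r=o(r^k)$. So $u\mapsto p$ is linear with kernel $\A_{k-1}$. By (A) it maps onto the homogeneous harmonic polynomials of degree $k$. Given such a $p$, choose a preimage $u$ minimizing $M$. Then~\eqref{e.uprime} gives
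\[
M(u)\leq M(u')\leq\|p\|_1+C\omega(r_0)M(u).
\]
Taking for $r_0$ a large multiple of $\Y$, we get $M(u)\leq2\|p\|_1$. Set $\Phi p:=u'$ for $p$ in a basis, and extend linearly. This proves~\eqref{e.Phi}.

\emph{Step 2. Excess decay.} Use Step 1 at order $k+1$. For $r\geq r_1$, a large multiple of $\Y$, the norms $\|\Phi p\|_r$ and $\|p\|_r$ differ by at most a factor two. Hence elements of $\A_{k+1}$ satisfy
\begin{equation}\label{e.growth}
\|\psi\|_{r'}\leq C(r'/r)^{k+1}\|\psi\|_r\qquad\text{for }r'\geq r\geq r_1 .
\end{equation}
We may assume $R\geq r_1$. Let $\psi_r\in\A_{k+1}$ attain $E(r):=\inf_{\psi\in\A_{k+1}}\|u-\psi\|_r$. Apply~\eqref{e.onestep} at order $k+1$ to $u-\psi_r$ with $q=0$, and replace the resulting $q'$ by $\Phi q'$. This gives $E(\theta r)\leq C(\theta^{k+2}+\omega(\theta r))E(r)$. Choosing $\theta$ small and then $r_1/\Y$ large, we obtain by iteration
\[
E(r)\leq C(r/R)^{k+3/2}\|u\|_R\qquad\text{for }r\in[r_1,R].
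\]
Sum the differences $\psi_{2r}-\psi_r$ over $r=2^jr_1$ with the help of~\eqref{e.growth}. The result is $\|u-\psi_{r_1}\|_r\leq C(r/R)^{k+3/2}\|u\|_R$ on the same range. Write $\psi_{r_1}=\Phi p$; then $\|p\|_R\leq C\|u\|_R$. The part $p'$ of $p$ of degree $k+1$ thus satisfies $\|\Phi p'\|_r\leq C(r/R)^{k+1}\|u\|_R$. So $\psi:=\Phi(p-p')$ satisfies~\eqref{e.Ck1}.
\end{proof}

From now on $\alpha$ and $\Y$ are those of Proposition~\ref{p.approx}, and $\Y(x)$ is the variable $\Y$ for the environment translated by $x\in\Zd$. Since $\Phi x_i-\phi_i$ is constant, \eqref{e.Phi} gives $\osc_{B_r}\chi\leq C(\Y+r^{1-\alpha}\Y^\alpha)$ for every $r>0$. Therefore, for $q\geq1$ and $x\in\Zd$,
\begin{equation}\label{e.oscchi}
\Big\|\osc_{B_r(x)}\chi\Big\|_{L^q}\leq C(q+r^{1-\alpha}q^\alpha),\qquad\Big\|\osc_{B_r(x)}\phi\Big\|_{L^q}\leq C(q+r).
\end{equation}

\section{Exponential tails for the correctors}\label{s.correctors}

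Fix $i$, and in this section write $\phi,\chi$ for $\phi_i,\chi_i$ and $\Xi$ for $\Xi(\phi_i)=g_i-\ahom\nabla\chi_i$. Stationarity and~\eqref{e.oscchi} give $\E[\nabla\chi]=0$, and hence $\E[\Xi]=0$. We first show that $\Xi$ is almost local. The error made in localizing it is the product of two small factors, one from Proposition~\ref{p.weak} and one from~\eqref{e.oscchi}. Set $\beta:=\alpha/2$.

\begin{lemma}\label{l.local}
Let $\ell\geq1$, $x\in\Zd$ and $U\supseteq B_{4K\ell}(x)$. If $h$ is deterministic and supported in $B_\ell(x)$, then for all $q\geq2$
\[
\big\|\la\Xi,h\ra-\E[\la\Xi,h\ra\,|\,\F(U)]\big\|_{L^q}\leq C\ell^{d-1-\beta}q^{1+\beta}\|h\|_{(\ell)} .
\]
\end{lemma}

\begin{proof}
Assume $x=0$ and $\|h\|_{(\ell)}=1$. By~\eqref{e.cacc}, a summation by parts and~\eqref{e.oscchi},
\begin{equation}\label{e.crude}
\|\la\Xi,h\ra\|_{L^q}\leq C\ell^{d-1}(\ell+q).
\end{equation}
This suffices when $q\geq\ell$, so let $q\leq\ell$. Let $\a^*$ be obtained by resampling the edges not contained in $U$, and mark the associated objects with a star. By Jensen's inequality it suffices to bound $\la\Xi-\Xi^*,h\ra$.

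Let $E$ be the event that the conclusion of Lemma~\ref{l.pi} holds for both environments, with $r=3K\ell$ and $t=\ell$. By~\eqref{e.crude}, the complement of $E$ contributes at most $C\ell^de^{-c\ell/q}\leq C\ell^d(q/\ell)^{1+\beta}$. On $E$ the two infinite clusters agree in $B_{3K\ell}$, and $\pi=\pi^*$ in $B_{2K\ell}$. So $\phi-\phi^*$ coincides in $B_{K\ell}$ with an element $u$ of $\A(B_{K\ell})$, and $\Xi-\Xi^*=\Xi(u)$ in $B_\ell$. Proposition~\ref{p.weak}(i) with $\kappa=\beta$ gives
\[
|\la\Xi-\Xi^*,h\ra|\leq Z\ell^{d-2}\Big(\osc_{B_{K\ell}}\chi+\osc_{B_{K\ell}}\chi^*\Big),\qquad\text{where}\quad\|Z\|_{L^{2q}}\leq C(q+\ell^\beta).
\]
By~\eqref{e.oscchi}, the $L^q$ norm of the right side is at most $C\ell^{d-1-\alpha}q^\alpha(q+\ell^\beta)$. Since $\alpha=2\beta$ and $q\leq\ell$, this is at most $C\ell^{d-1-\beta}q^{1+\beta}$.
\end{proof}

\begin{proposition}\label{p.fluct}
Let $q\geq2$ and let $S$ be a finite set of dyadic numbers $r\geq q$. Let $h=\sum_{r\in S}h_r$, where $h_r$ is deterministic, supported in $B_{4r}$, and satisfies $\|h_r\|_{(r)}\leq r^{1-d}$. Then
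\[
\|\la\Xi,h\ra\|_{L^q}\leq C\big(q+\indc_{\{d=2\}}\sqrt{q|S|}\big).
\]
\end{proposition}

\begin{proof}
Choose $\xi\in C_c^\infty(B_d)$ with $\sum_{z\in\Zd}\xi(\cdot-z)=1$. For dyadic $\ell$, set $\xi_{\ell,z}:=\xi(\cdot/\ell-z)$ and $\F_{\ell,z}:=\F(B_{4dK\ell}(\ell z))$, and define
\[
P_\ell(h):=\sum_{z\in\Zd}\E\big[\la\Xi,\xi_{\ell,z}h\ra\,\big|\,\F_{\ell,z}\big].
\]
With $h^{>\ell}:=\sum_{r>\ell}h_r$, we have the decomposition
\[
\la\Xi,h\ra=P_1(h)+\sum_{\ell}(P_{2\ell}-P_\ell)(h^{>\ell})+\sum_{r\in S}\big(\la\Xi,h_r\ra-P_r(h_r)\big).
\]
By Lemma~\ref{l.local}, the last sum has $L^q$ norm at most $C\sum_{r\in S}q(q/r)^\beta\leq Cq$.

The term indexed by $\ell$ in the middle sum equals $\sum_{z,z'}Y_{z,z'}$, where
\[
Y_{z,z'}:=\E[X_{z,z'}\,|\,\F_{2\ell,z'}]-\E[X_{z,z'}\,|\,\F_{\ell,z}],\qquad X_{z,z'}:=\la\Xi,\xi_{\ell,z}\,\xi_{2\ell,z'}\,h^{>\ell}\ra .
\]
For each $z$ only boundedly many $z'$ contribute, and for these $\F_{\ell,z}\subseteq\F_{2\ell,z'}$. The variables $Y_{z,z'}$ are centered, and they split into a bounded number of independent families. Lemma~\ref{l.local} gives, for all $m\geq2$,
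\[
\|Y_{z,z'}\|_{L^m}\leq Cm^{1+\beta}\ell^{d-1-\beta}b(z),\qquad b(z):=\sum_{r\in S,\ r\geq\ell,\ \ell|z|\leq Cr}r^{1-d}.
\]
The sum defining $b(z)$ is comparable to its largest term. Hence
\[
\|b\|_{\ell^\infty}\leq C\max(q,\ell)^{1-d},\qquad\|b\|_{\ell^2}^2\leq C\ell^{-d}\sum_{r\in S,\,r\geq\ell}r^{2-d}.
\]
Let $N:=|S|$ if $d=2$ and $N:=1$ otherwise. By (E),
\[
\big\|(P_{2\ell}-P_\ell)(h^{>\ell})\big\|_{L^q}\leq C\ell^{-\beta}\sqrt{qN}+Cq\min\big\{(\ell/q)^{d-1-\beta},\,(q/\ell)^\beta\big\}.
\]
The sum of these bounds over dyadic $\ell$ is at most $C(\sqrt{qN}+q)$. Finally, $P_1(h)$ obeys the bound for $\ell=1$, by the same argument with~\eqref{e.crude} and $\E[\Xi]=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.corr}]
By Chebyshev's inequality it suffices to show that, for dyadic $q\geq2d$,
\begin{equation}\label{e.moment}
\|\chi(x)-\chi(y)\|_{L^q}\leq C\Big(q+\indc_{\{d=2\}}\sqrt{q\log(2+|x-y|)}\Big).
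\end{equation}
Let $R$ be the least dyadic number with $R\geq\max(q,|x-y|)$, and write $\chi^r:=\chi*\eta_r$. By~\eqref{e.oscchi}, $\|\chi(x)-\chi^q(x)\|_{L^q}\leq Cq$. Let $r\geq q$. By~\eqref{e.zeta} and~\eqref{e.laplace},
\[
\chi^r(x)-\chi^{2r}(x)=\int\phi\,\Delta\zeta_r(\cdot-x)=\ahom^{-1}\la\Xi,H_{\zeta_r}(\cdot-x)\ra+O\Big(r^{-2}\osc_{B_{8r}(x)}\phi\Big).
\]
The last term has $L^q$ norm at most $C/r$. Sum over dyadic $r\in[q,R)$ and apply Proposition~\ref{p.fluct}. This shows that $\|\chi(x)-\chi^R(x)\|_{L^q}$ is bounded by the right side of~\eqref{e.moment}. The same holds at $y$.

For dyadic $r\geq R$, repeat the argument with the test function $\zeta_r(\cdot-x)-\zeta_r(\cdot-y)$. Its derivatives are smaller than those of $\zeta_r$ by the factor $CR/r$. Proposition~\ref{p.fluct} with $S=\{r\}$ gives
\[
\big\|(\chi^r-\chi^{2r})(x)-(\chi^r-\chi^{2r})(y)\big\|_{L^q}\leq CqR/r .
\]
By sublinearity, $\chi^r(x)-\chi^r(y)\to0$ as $r\to\infty$. Summing over $r\geq R$ yields $\|\chi^R(x)-\chi^R(y)\|_{L^q}\leq Cq$, which completes the proof.
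\end{proof}

\section{Homogenization error estimates for the Dirichlet problem}\label{s.dirichlet}

We now prove Theorems~\ref{t.homog} and~\ref{t.reg}. We first define a good event, and the rest of the argument takes place in a fixed environment.

Let $T\leq R$ be dyadic, with $T\geq\max(2d,\log R)$. Put $H:=\sum_{T\leq r<R}H_{\zeta_r}$, the sum being over dyadic $r$. Let $\Omega(R,T)$ be the event that, for all lattice points $x\in B_R$ and all $i$,
\begin{equation}\label{e.good}
\Y(x)\leq T,\qquad|\chi(x)|+R\,|\Xi(\phi_i)*\eta_R|(x)+|\Xi(\phi_i)*H|(x)\leq C_1T .
\end{equation}
Here $\Xi(\phi_i)*H$ is the matrix of lattice convolutions of the components. Apply Theorem~\ref{t.corr} and Proposition~\ref{p.fluct} with $t=q=T$. Since $\sqrt{T\log R}\leq T$, for a suitable $C_1$ we get
\begin{equation}\label{e.goodprob}
\P[\Omega(R,T)]\geq1-CR^de^{-cT}.
\end{equation}
On this event $|\pi(x)-x|\leq T$ in $B_{R/2}$, by Proposition~\ref{p.approx}(a). Moreover, \eqref{e.Ck1} holds around every point of $B_{R/2}$, down to radius $T$.

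\subsection{An approximate mean value property}

\begin{lemma}\label{l.mean}
Assume that $\Omega(R,T)$ holds. Let $\sigma\geq T$, $B_{K\sigma}(x)\subseteq B_{R/2}$ and $u\in\A(B_{K\sigma}(x))$. Then
\[
|u-u*\eta_\sigma|(x)+\sigma^2|\Delta(u*\eta_\sigma)|(x)\leq C\,\frac T\sigma\,\sup_{B_{K\sigma}(x)}|u| .
\]
\end{lemma}

\begin{proof}
We normalize the supremum to be $1$.

\emph{Step 1.} We show that, if $h$ is supported in $B_{4\sigma}(x)$ and $\|h\|_{(\sigma)}\leq1$, then
\begin{equation}\label{e.sharpweak}
|\la\Xi(u),h\ra|\leq CT\sigma^{d-2}.
\end{equation}
Use~\eqref{e.identity} with $\a'=\a$, $\phi'=\phi$ and $v=u$. The first term vanishes. The second is at most $CT\sigma^{d-2}$ by~\eqref{e.cacc} and~\eqref{e.good}. It remains to estimate $\la g_i,w\ra$, where $w:=u^+\nabla h_i$.

By~\eqref{e.Ck1} with $k=0$, the oscillation of $w$ on any ball of radius $3T$ is at most $CT\sigma^{-2}$. Hence $w_1:=w*\eta_T$ and $w_2:=w_1*\eta_T$ are supported in $B_{8\sigma}(x)$ and satisfy
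\[
|w-w_2|\leq CT\sigma^{-2},\qquad|w_1|\leq C\sigma^{-1},\qquad|\nabla w_1|+|\nabla w_2|\leq C\sigma^{-2}.
\]
By~\eqref{e.cacc} and~\eqref{e.good}, $\sum_{B_{8\sigma}(x)}|g_i|\leq C\sigma^d$. So $|\la g_i,w-w_2\ra|\leq CT\sigma^{d-2}$. Next,
\[
\la g_i,w_2\ra=\ahom\la\nabla\chi_i,w_2\ra+\la\Xi(\phi_i)*\eta_T,w_1\ra .
\]
By~\eqref{e.zeta}, $\Xi(\phi_i)*\eta_T$ is the sum of $\Xi(\phi_i)*\eta_R$ and the lattice divergence of $\Xi(\phi_i)*H$. Summing by parts and using~\eqref{e.good}, we bound both terms by $CT\sigma^{d-2}$. This proves~\eqref{e.sharpweak}.

Combine~\eqref{e.sharpweak} with~\eqref{e.laplace}, for the translates of $\eta_\sigma$ and $\zeta_\sigma$. We obtain
\begin{equation}\label{e.onescale}
\sigma^2|\Delta(u*\eta_\sigma)|(x)+|u*\eta_\sigma-u*\eta_{2\sigma}|(x)\leq C\,\frac T\sigma\,\sup_{B_{K\sigma}(x)}|u| .
\end{equation}

\emph{Step 2.} It remains to bound $|u-u*\eta_\sigma|(x)$, and we may assume that $\sigma/T$ is large. By~\eqref{e.Ck1} with $k=1$, there is $\psi=b+p\cdot\phi$ such that $f:=u-\psi$ satisfies
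\[
\sup_{B_s(x)}|f|\leq C(s/\sigma)^2\qquad\text{for }T\leq s\leq K\sigma .
\]
In particular $|\psi|\leq C$ in $B_\sigma(x)$. Since $|\chi|\leq CT$, this forces $|p|\leq C/\sigma$, and therefore $|\psi-\psi*\eta_\sigma|(x)\leq CT/\sigma$. Now apply~\eqref{e.onescale} to $f$ at the scales $s=2^{-j}\sigma\geq T$. This gives
\[
|f-f*\eta_\sigma|(x)\leq C\Big(\frac T\sigma\Big)^2+C\sum_s\frac Ts\Big(\frac s\sigma\Big)^2\leq C\,\frac T\sigma .\qedhere
\]
\end{proof}

\begin{lemma}\label{l.twosided}
Assume that $\Omega(R,T)$ holds. Let $\rho\geq T$ and $K_0:=2\cdot8^4$.
\begin{enumerate}
\item[(i)] If $B_\rho(x)\subseteq B_{R/2}$ and $u\in\A(B_\rho(x))$, there is a harmonic $\bar u$ on $B_{3\rho/4}(x)$ with
\[
\sup_{B_{3\rho/4}(x)}|u-\bar u|\leq C\,\frac T\rho\,\sup_{B_\rho(x)}|u| .
\]
\item[(ii)] If $B_{K_0\rho}(x)\subseteq B_{R/2}$ and $\bar u$ is harmonic in $B_{K_0\rho}(x)$, there is $u\in\A(B_{2\rho}(x))$ with
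\[
\sup_{B_{2\rho}(x)}|u-\bar u|\leq C\,\frac T\rho\,\sup_{B_{K_0\rho}(x)}|\bar u| .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that $\rho/T$ is large, and we use coordinates centered at $x$. For~(i), let $\sigma:=\rho/(4K)$ and let $\bar u$ be the harmonic function in $B_{3\rho/4}$ with the boundary values of $u*\eta_\sigma$. The bound follows from Lemma~\ref{l.mean} and the maximum principle. We prove~(ii) in two steps.

\emph{Step 1. A suboptimal rate.} Let $\bar u$ be harmonic in $B_{2\rho}$ with $|\bar u|\leq1$. Let $u\in\A(B_\rho)$ equal $\bar u$ at the vertices of $\Ci$ in $B_{\rho+1}\setminus B_\rho$. We claim that
\begin{equation}\label{e.quarter}
\|u-\bar u\|_{\rho/2}\leq C(T/\rho)^{1/4}.
\end{equation}
If $|y|=\rho$ and $\rho\leq|z|\leq\rho+1$, then $|z-y|^2\leq3\rho-2y\cdot(z-y)$. By Taylor's formula there are vectors $p^\pm$, depending on $y$, with $|p^\pm|\leq C/\rho$ and
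\[
\pm(\bar u(z)-\bar u(y))\leq p^\pm\cdot(z-y)+C/\rho\qquad\text{for all such }z .
\]
Replacing the affine function $p^\pm\cdot z$ by the solution $p^\pm\cdot\phi$ costs at most $CT/\rho$. The maximum principle then gives $|u(z)-\bar u(y)|\leq C(|z-y|+T)/\rho$ for all $z\in\Ci\cap B_\rho$.

Let $\sigma:=(T/\rho)^{1/4}\rho$ and $B':=B_{\rho-2K\sigma}$. We have just seen that $|u-\bar u|\leq C\sigma/\rho$ on $\partial B'$. By Lemma~\ref{l.mean}, $|u-u*\eta_\sigma|\leq CT/\sigma$ and $|\Delta(u*\eta_\sigma)|\leq CT\sigma^{-3}$ in the closure of $B'$. The maximum principle for $u*\eta_\sigma-\bar u$ gives $|u-\bar u|\leq C(\sigma/\rho+T\rho^2\sigma^{-3})$ in $B'$. This is~\eqref{e.quarter}.

\emph{Step 2. Iteration.} Normalize $\|\bar u\|_{K_0\rho}=1$. Put $\delta:=T/\rho$, $\rho_n:=8^{-n}K_0\rho$ and $\bar u_0:=\bar u$. Suppose that $\bar u_n$ is harmonic in $B_{\rho_n}$ and bounded there by $C\delta^{n/4}$. Step 1 gives a solution $u_n$ with $\|u_n-\bar u_n\|_{\rho_n/4}\leq C\delta^{(n+1)/4}$. Part~(i) gives a harmonic function $\bar v_n$ with $\|u_n-\bar v_n\|_{\rho_{n+1}}\leq C\delta$. Then $\bar u_{n+1}:=\bar u_n-\bar v_n$ is harmonic in $B_{\rho_{n+1}}$, and for $n\leq3$ it is bounded there by $C\delta^{(n+1)/4}$. Since $\bar u=\bar v_0+\cdots+\bar v_3+\bar u_4$ in $B_{\rho_4}=B_{2\rho}$, the solution $u:=u_0+\cdots+u_3$ satisfies~(ii).
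\end{proof}

\subsection{Proofs of the main theorems}

For an integer $y\geq1$ and dyadic $R$, let $T(y,R)$ be the least dyadic number larger than $y+2d+C_2\log R$. Let $\X_0$ be the least $y$ such that $\Omega(R,T(y,R))$ holds for all dyadic $R\geq T(y,R)$. If $C_2$ is large, then~\eqref{e.goodprob} and a union bound give $\P[\X_0>y]\leq Ce^{-cy}$. We define
\[
\X:=\max\{\X_0,\Y,2\}.
\]

\begin{proof}[Proof of Theorem~\ref{t.homog}]
Let $R\geq\X$. Choose a dyadic $R'\in[10K_0R,20K_0R)$ and put $T:=T(\X_0,R')$, so that $T\leq C\ep R$. If $T/R$ is larger than a fixed constant, then (i) holds with $\bar u=0$ by Proposition~\ref{p.approx}(b), and (ii) holds by the maximum principle. We thus assume that $T/R$ is small. In particular $\Omega(R',T)$ holds.

Lemma~\ref{l.twosided}(i) with $\rho=2R/3$ and Proposition~\ref{p.approx}(b) give a harmonic $\bar u$ with
\begin{equation}\label{e.interior}
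\|u-\bar u\|_{R/2}\leq C\ep\|u\|_{2R/3}\leq C\ep\|u\|_{\uL^2(\Ci\cap B_R)} .
\end{equation}
This proves (i).

For (ii), assume $\|\bar u\|_{C^\gamma}=1$ and let $f:=\bar u(\cdot/R)$. Put $W:=f$ if $\gamma\leq1$, and $W:=f+\chi\cdot Df$ if $\gamma>1$. Then $|W-f|\leq CT/R$ in $B_{2R}$. Let $L$ be a large constant depending on $U$, and set
\[
\rho(x):=\max\{\dist(x,\partial(RU)),\,LT\}.
\]

\emph{Step 1. Local approximation.} Let $x\in\Ci\cap RU$ and $\rho=\rho(x)$. We claim that there is $v\in\A(B_{2\rho/K_0}(x))$ with
\begin{equation}\label{e.localW}
|v-W|\leq CT\rho^{\gamma-1}R^{-\gamma}\qquad\text{in }B_{2\rho/K_0}(x).
\end{equation}
Let $P$ be the Taylor polynomial of $f$ at $x$, of degree $0$ if $\gamma\leq1$ and degree $1$ otherwise. Then $|f-P|\leq C(\rho/R)^\gamma$ in $B_\rho(x)$. If $\rho>LT$, then $f-P$ is harmonic in this ball, and Lemma~\ref{l.twosided}(ii) gives a solution $v_0$ within $C(T/\rho)(\rho/R)^\gamma$ of it. If $\rho=LT$, then $v_0=0$ has this property. Take $v:=v_0+P\circ\phi$. The only additional error is $\chi\cdot(Df(x)-Df)$ in the case $\gamma>1$, and it obeys~\eqref{e.localW}.

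\emph{Step 2. A walk on balls.} Let $X$ be the discrete-time random walk that jumps with probabilities proportional to $\a$. We write $P_x$ and $E_x$ for its law and expectation, and $\tau$ for its exit time from $RU$. Thus $u(x)=E_x[f(X_\tau)]$. Let $\tau_0:=0$ and $\rho_n:=\rho(X_{\tau_n})$, and let $\tau_{n+1}$ be the first exit time after $\tau_n$ from $B_{\rho_n/K_0}(X_{\tau_n})$. Apply~\eqref{e.localW} and optional stopping between $\tau_n$ and $\min(\tau_{n+1},\tau)$. This gives
\begin{equation}\label{e.walk}
\big|E_x[W(X_\tau)]-W(x)\big|\leq CTR^{-\gamma}\,E_x\Big[\sum_{n:\,\tau_n<\tau}\rho_n^{\gamma-1}\Big].
\end{equation}
We show in Step 3 that, for every $s\in[LT,R]$,
\begin{equation}\label{e.visits}
M_s:=\sup_xE_x\big[\#\{n:\tau_n<\tau,\ s\leq\rho_n<2s\}\big]\leq C .
\end{equation}
Given this, the right side of~\eqref{e.walk} is at most $CTR^{-\gamma}\sum_ss^{\gamma-1}$, where $s$ runs over the numbers $2^jLT\leq R$. In the three cases $\gamma<1$, $\gamma=1$ and $\gamma>1$, this is bounded by $C(T/R)^\gamma$, $C(T/R)\log(R/T)$ and $CT/R$ respectively. This proves (ii).

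\emph{Step 3. Proof of~\eqref{e.visits}.} The quantity $M_s$ is finite because $RU$ is bounded. By the strong Markov property it suffices to consider $x\in\Ci\cap RU$ with $s\leq\rho(x)<2s$. Since $U$ is Lipschitz, there are $c_1=c_1(U)>0$ and a ball $B_{c_1s}(y)$, disjoint from $RU$, with $s':=|y-x|\in[c_1s,3s]$. Let $\tau'$ be the exit time from $B_{s'}(x)$, and put $e:=(y-x)/s'$.

Harmonic polynomials are dense in $C(\partial B_1)$. So there is one, $Q$, with $Q(0)\geq1$ and $Q\leq-1$ on $\partial B_1\setminus B_{c_1/6}(e)$. Up to a rotation it depends only on $c_1$. If $L$ is large, Lemma~\ref{l.twosided}(ii) and optional stopping give
\[
E_x\big[Q((X_{\tau'}-x)/s')\big]\geq1-CT/s'\geq\tfrac12 .
\]
The random variable in the expectation is bounded by $C$, and it is negative unless $X_{\tau'}\in B_{c_1s}(y)$. Hence $P_x[\tau\leq\tau']\geq c$.

The process $\phi(X)$ is a martingale. As $|\chi|\leq CT$ and $L$ is large, each completed step with $\rho_n\geq s$ displaces it by at least $s/(2K_0)$. On the other hand $|\phi(X_{\tau'})-\phi(x)|\leq Cs$. By the orthogonality of martingale increments, the expected number of such steps started before $\tau'$ is at most $C$. A step started at or after $\tau'$ is counted in~\eqref{e.visits} only if $\tau>\tau'$. Therefore $M_s\leq C+(1-c)M_s$, which gives~\eqref{e.visits}.
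\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.reg}]
For $r\geq\X$ we have $(\X+\log r)/r\leq C(\delta)(\X/r)^\delta$. By~\eqref{e.interior}, which holds trivially with $\bar u=0$ when $T/R$ is not small, the hypotheses of Proposition~\ref{p.reg} are satisfied with $\X$ and $\delta$ in place of $\Y$ and $\alpha$. Then~\eqref{e.Phi} gives (i). Part (ii) follows from~\eqref{e.Ck1} in $B_{2R/3}$ and Proposition~\ref{p.approx}(b).
\end{proof}

\section{Optimality}\label{s.optimal}

We say that there is a \emph{tube of length $n$ at $x$} if the $n$ edges of the segment from $x$ to $x+ne_1$ are open, and all other edges at $x,x+e_1,\ldots,x+(n-1)e_1$ are closed. A function satisfying~\eqref{e.eq} at these $n$ vertices is constant on the whole segment. If $\p<1$, a tube has probability at least $e^{-Cn}$.

The tube is \emph{attached} if $x+ne_1$ is connected to infinity within the half-space $\{y:y_1\geq x_1+n\}$. This connection is independent of the tube. It has positive probability, because half-spaces percolate when $\p>\pc$~\cite{GM}.

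\begin{proof}[Proof of Theorem~\ref{t.opt}]
If there is an attached tube of length $n$ at the origin, then $\phi_1(0)=\phi_1(ne_1)$. This gives (i). On the same event, if $n<R$, the solution in (ii) is constant on the tube while $x_1/R$ varies by $n/R$. So $\mathcal E_R\geq n/(2R)$.

For the second claim of (ii), take $n=\lfloor c\log R\rfloor$ with $c$ so small that an attached tube has probability at least $R^{-1/2}$. The ball $B_{R/2}$ contains $R^{3/4}$ disjoint cubes of side $10(\log R)^2$. Independently for each cube, with probability at least $R^{-1/2}$, there is a tube at its center whose cluster within the cube has diameter greater than $(\log R)^2$. With probability tending to one this happens in some cube, and by Lemma~\ref{l.pi} that cluster is infinite. Then $\mathcal E_R\geq n/(2R)$.

For (iii), let $R\geq2r$ be an integer. By the FKG inequality, there are attached tubes of length $R$ at both $0$ and $2e_2$ with probability at least $e^{-CR}$. Let $u$ equal $1$ on the first tube, $-1$ on the second, and $0$ elsewhere on $\Ci$. Then $u\in\A(B_R)$, and
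\[
\inf_{b\in\R}\sum_{\Ci\cap B_r}(u-b)^2\geq r,\qquad\sum_{\Ci\cap B_R}u^2\leq2R .
\]
If $\X'\leq r$, the assumed estimate implies $r\leq C(r/R)^2R$. This remains true if the norms are normalized by the number of cluster points, as in~\cite{AD}. It is false when $R/r$ is a large constant. Hence $\X'>r$ on this event.
\end{proof}

\begin{thebibliography}{99}
\small

\bibitem{AP} P. Antal and A. Pisztora. On the chemical distance for supercritical Bernoulli percolation. \emph{Ann. Probab.} 24, 1996.

\bibitem{AD} S. Armstrong and P. Dario. Elliptic regularity and quantitative homogenization on percolation clusters. \emph{Comm. Pure Appl. Math.} 71, 2018. Numbering as in arXiv:1609.09431.

\bibitem{AK} S. Armstrong and T. Kuusi. Renormalization group and elliptic homogenization in high contrast. \emph{Invent. Math.} 242, 2025.

\bibitem{AKL} S. Armstrong, T. Kuusi and A. Loher. Homogenization at a polynomial scale in high contrast. arXiv:2609.27647.

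\bibitem{AKM} S. Armstrong, T. Kuusi and J.-C. Mourrat. \emph{Quantitative stochastic homogenization and large-scale regularity}. Grundlehren Math. Wiss. 352, Springer, 2019.

\bibitem{AS} S. Armstrong and C. Smart. Quantitative stochastic homogenization of convex integral functionals. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 49, 2016.

\bibitem{AL} M. Avellaneda and F.-H. Lin. Compactness methods in the theory of homogenization. \emph{Comm. Pure Appl. Math.} 40, 1987.

\bibitem{Ba} M. Barlow. Random walks on supercritical percolation clusters. \emph{Ann. Probab.} 32, 2004.

\bibitem{BDKY} I. Benjamini, H. Duminil-Copin, G. Kozma and A. Yadin. Disorder, entropy and harmonic functions. \emph{Ann. Probab.} 43, 2015.

\bibitem{BB} N. Berger and M. Biskup. Quenched invariance principle for simple random walk on percolation clusters. \emph{Probab. Theory Related Fields} 137, 2007.

\bibitem{BBHK} N. Berger, M. Biskup, C. Hoffman and G. Kozma. Anomalous heat-kernel decay for random walk among bounded random conductances. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 44, 2008.

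\bibitem{Da} P. Dario. Optimal corrector estimates on percolation cluster. \emph{Ann. Appl. Probab.} 31, 2021. Numbering as in arXiv:1805.00902.

\bibitem{DG} P. Dario and C. Gu. Quantitative homogenization of the parabolic and elliptic Green's functions on percolation clusters. \emph{Ann. Probab.} 49, 2021.

\bibitem{DP} J.-D. Deuschel and A. Pisztora. Surface order large deviations for high-density percolation. \emph{Probab. Theory Related Fields} 104, 1996.

\bibitem{DGO} M. Duerinckx, A. Gloria and F. Otto. The structure of fluctuations in stochastic homogenization. \emph{Comm. Math. Phys.} 377, 2020.

\bibitem{GNO} A. Gloria, S. Neukamm and F. Otto. A regularity theory for random elliptic operators. \emph{Milan J. Math.} 88, 2020.

\bibitem{GO} A. Gloria and F. Otto. The corrector in stochastic homogenization: optimal rates, stochastic integrability, and fluctuations. arXiv:1510.08290.

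\bibitem{GQ} A. Gloria and S. Qi. Moment bounds on correctors for the degenerate random conductance model. arXiv:2605.20115.

\bibitem{GM} G. Grimmett and J. Marstrand. The supercritical phase of percolation is well behaved. \emph{Proc. Roy. Soc. London Ser. A} 430, 1990.

\bibitem{Gu} C. Gu. An efficient algorithm for solving elliptic problems on percolation clusters. \emph{Ann. Appl. Probab.} 32, 2022. Numbering as in arXiv:1907.13571.

\bibitem{GHL} C. Gu, T. Hutchcroft and X. Li. Diffusivity and metric exponents for slightly supercritical percolation in high dimensions. arXiv:2611.30115.

\bibitem{HMO} P. Hitczenko, S. Montgomery-Smith and K. Oleszkiewicz. Moment inequalities for sums of certain independent symmetric random variables. \emph{Studia Math.} 123, 1997.

\bibitem{KC} A. Kuchibhotla and A. Chakrabortty. Moving beyond sub-Gaussianity in high-dimensional statistics: applications in covariance estimation and linear regression. \emph{Inf. Inference} 11, 2022.

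\bibitem{MP} P. Mathieu and A. Piatnitski. Quenched invariance principles for random walks on percolation clusters. \emph{Proc. R. Soc. A} 463, 2007.

\bibitem{MR} P. Mathieu and E. Remy. Isoperimetry and heat kernel decay on percolation clusters. \emph{Ann. Probab.} 32, 2004.

\bibitem{PP} M. Penrose and A. Pisztora. Large deviations for discrete and continuous percolation. \emph{Adv. in Appl. Probab.} 28, 1996.

\bibitem{Pe} G. Pete. A note on percolation on $\mathbb Z^d$: isoperimetric profile via exponential cluster repulsion. \emph{Electron. Commun. Probab.} 13, 2008.

\bibitem{SS} V. Sidoravicius and A.-S. Sznitman. Quenched invariance principles for walks on clusters of percolation or among random conductances. \emph{Probab. Theory Related Fields} 129, 2004.

\bibitem{St} G. Stampacchia. Le probl\`eme de Dirichlet pour les \'equations elliptiques du second ordre \`a coefficients discontinus. \emph{Ann. Inst. Fourier} 15, 1965.

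\bibitem{Ta} M. Talagrand. Concentration of measure and isoperimetric inequalities in product spaces. \emph{Publ. Math. Inst. Hautes \'Etudes Sci.} 81, 1995.

\bibitem{Ti} \'A. Tim\'ar. Boundary-connectivity via graph theory. \emph{Proc. Amer. Math. Soc.} 141, 2013.

\end{thebibliography}

\end{document}
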